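\documentclass[12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pk}{\mathfrak{a}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\F}{\mathcal{F}}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{hypothesis}[proposition]{Hypothesis}

\title{Roughness of an interface at the depinning transition in a random elastic medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study an interface that is driven through a Gaussian random medium according to $g_t=-(-\Delta)^{1/2}g+\varphi(x,g)+F$, $x\in\Z$. This is the standard model for phase boundaries, crack fronts and contact lines. A scaling argument, once believed to be exact, predicts that a critically pinned interface of length $L$ has width $L^{1/3}$. We prove that this prediction is false, even up to powers of $\log L$: the width exceeds $L^{1/3}\exp(c\sqrt{\log L})$ for infinitely many $L$. If the width follows a power law, with or without slowly varying corrections, then the roughness exponent is strictly larger than $1/3$.
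\end{abstract}

\section{Introduction}

Martensitic phase boundaries, crack fronts and contact lines move through materials that are full of defects, and the force that straightens them is transmitted by an elastic bulk. Dondl and Bhattacharya~\cite{DB} argue that such an interface, if nearly flat, is the graph of a solution of
\begin{equation}\label{model}
g_t=-(-\Delta)^{1/2}g+\varphi(x,g)+F .
\end{equation}
For periodic $\varphi$ they establish a threshold force, as Dirr and Yip~\cite{DY} had done for the Laplacian, and they observe a square-root law for the velocity above it. For random $\varphi$ they refer to critical exponents that are known from scaling arguments and simulations. This paper is about the most basic of these exponents, for a one-dimensional interface.

At the threshold, a segment of length $L$ is expected to have a width $w\approx L^\zeta$. A short calculation suggests the value of $\zeta$. The elastic force on the segment is of order $w/L$, and the average of $\varphi$ over a box of size $L\times w$ is of order $(Lw)^{-1/2}$. The two balance when
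\begin{equation}\label{NF}
w\approx L^{1/3}.
\end{equation}
Narayan and Fisher~\cite{NF} argued that this type of balance gives the exact exponent, and Erta\c{s} and Kardar~\cite{EK} obtained $\zeta=1/3$ for~\eqref{model}. The prediction was later contested. A two-loop field theory produces a positive correction~\cite{LWC}, and simulations give $\zeta\approx0.39$~\cite{RK}. The exponent of the correlation length is tied to $\zeta$ by the scaling relation $\nu=1/(1-\zeta)$, so the question is also whether $\nu=3/2$.

The rigorous theory of driven interfaces in random media deals mainly with the two sides of the transition. Pinning at small force is proved in~\cite{DDS} for the Laplacian and in~\cite{DST} for~\eqref{model}. Criteria for ballistic motion in related models are given in~\cite{BT,FI}. Exact roughness exponents are known for certain \emph{ground states}: for the Laplacian in a Brownian potential, the analogue of~\eqref{NF} is correct~\cite{DEP}. We know of no rigorous result that decides whether~\eqref{NF} holds at depinning.

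In Section~\ref{sec:model} we set up the problem. As in the simulations, we take $x\in\Z$ and $g(x)\in\R$. We hold the interface at height zero for $|x|>L$, release the remaining part far below, and call $\eta_L$ the state in which it comes to rest. Its \emph{width} is its distance from the best deterministic profile,
\begin{equation}\label{width}
w(L)=\min\Big\{t\ge1:\ \P\big(\max_x|\eta_L(x)-b(x)|>t\big)\le10^{-3}\text{ for some deterministic }b\Big\}.
\end{equation}
This quantity does not depend on $F$ (Proposition~\ref{prop:pinned}). The clamped interface bows out until the elastic force has brought it back to the threshold, so $w$ measures the critical roughness without any tuning.

\begin{theorem}[The width is not of order $L^{1/3}$]\label{thm:main}
Let $\varphi$ satisfy Hypothesis~\ref{hyp} below.\\
i) There is $c>0$ such that $w(L)\ge cL^{1/3}$ for all $L$, and
\[
w(L)\ge L^{1/3}\exp\big(c\sqrt{\log L}\big)\quad\text{for infinitely many }L.
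\]
ii) Suppose that, for some $\Gamma<\infty$ and $\gamma<1$,
\begin{equation}\label{flat}
w(R)\le\Gamma(R/r)^\gamma\,w(r)\quad\text{for all }R\ge r\ge1 .
\end{equation}
Then there are $c,\delta>0$ such that $w(L)\ge cL^{1/3+\delta}$ for all $L$.\\
iii) If $w(L)/L^\zeta$ is slowly varying, or bounded above and below by positive constants, then $\zeta>1/3$.
\end{theorem}

Condition~\eqref{flat} says that the slope $w(L)/L$ decays at some uniform rate, that is, that the interface is nearly flat on large scales. We do not prove it, nor do we prove that the exponent $\zeta$ exists. Part i) needs no such assumption.

The balance~\eqref{NF} treats all points of the box as equally important. In fact the threshold responds only to the medium along the last pinned state. We show that the possible positions of this state can be partly predicted while the medium is being revealed, and that each length scale rules out a fixed fraction of them. Section~\ref{sec:fluct} relates such predictions to the width (Proposition~\ref{prop:variance}). It also uses the interface's own fluctuations to build regions that throw it forward. In Section~\ref{sec:skip} we prove that such a region makes the interface jump over points nearby (Theorem~\ref{thm:skip}). The scales are combined in Section~\ref{sec:power}.

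Several tools are borrowed. The ordering of pinned states goes back to Middleton~\cite{Mi}, and the invariance under shears is the statistical tilt symmetry of the physics literature, see~\cite{NF,DEP}. The bound $w\ge cL^{1/3}$ is of the type found by Chayes, Chayes, Fisher and Spencer~\cite{CCFS}. We derive it by a martingale argument as in Newman and Piza~\cite{NP}. The idea of improving such a bound by a partial exploration is familiar from percolation~\cite{BKS}. The treatment of rare defects in Proposition~\ref{prop:tails} is in the spirit of~\cite{BT}, and the barrier in Proposition~\ref{prop:forward} is modelled on~\cite{DST}.

\section{A model of an interface in a random medium}\label{sec:model}

\subsection{The medium and its pinned states}

We write $A=(-\Delta)^{1/2}$ for the operator on $\Z$ with symbol $2|\sin(k/2)|$,
\[
Ag(x)=\sum_{z\ne x}J(x-z)\big(g(x)-g(z)\big),\qquad J(z)=\frac1{\pi(z^2-1/4)}.
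\]
Note that $\|Ag\|_2=\|\nabla g\|_2$, where $\nabla$ is the difference operator.

\begin{hypothesis}\label{hyp}
We have $\varphi(x,y)=\int\rho(y-y')\,\xi_x(\mathrm{d}y')$, where the $\xi_x$, $x\in\Z$, are independent white noises on $\R$. The function $\rho\ge0$ is smooth and supported in $[-1,1]$, and $\bar\rho=\int\rho>0$.
\end{hypothesis}

The strength of the disorder is arbitrary. Events that are increasing in $\varphi$ are positively correlated. This is Harris' inequality, applied to averages of $\xi$ over finer and finer intervals. Some events below are defined by a quantifier over interfaces. They are measurable once all $\sigma$-algebras are completed.

A \emph{window} of radius $r$ is a translate of $I_r=\{x\in\Z:|x|\le r\}$. For a window $I$, we denote by $\frac12I$ the concentric window of half the radius, and by $d_I(x)$ the distance from $x$ to $\Z\setminus I$. Functions on $I$ are extended by zero, and $G_I$ is the inverse of $A$ on such functions. A configuration $b$ outside $I$ exerts the load $f_{I,b}$ on $I$ and has the harmonic extension $h_{I,b}$, where
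\[
f_{I,b}(x)=\sum_{z\notin I}J(x-z)b(z),\qquad h_{I,b}=G_If_{I,b},\qquad b-h_{I,b}=G_IAb\ \text{ on }I.
\]
A \emph{supersolution on $I$ with load $f$} is a function $g\colon I\to\R$ with
\[
Ag\ge\varphi(\cdot,g)+F+f\quad\text{on }I .
\]
If $f=f_{I,b}$, we speak of a supersolution with \emph{exterior data} $b$.

\begin{proposition}[Pinned states]\label{prop:pinned}
Almost surely, for every $I$ and $f$ there is a least supersolution $S_I(f)$. It satisfies the inequality with equality and is increasing in $f$ and $\varphi$. Furthermore:\\
i) If $g=S_I(f)$ and $I'\subset I$, then $g=S_{I'}(f+f_{I',g})$ on $I'$.\\
ii) For deterministic $f$, the function $S_I(f)-G_If$ has the law of $S_I(0)$, and all its moments are finite.
\end{proposition}

\begin{proof}
The variables $\sup_y|\varphi(x,y)|/(1+|y|)^{1/2}$ have all moments, and $A\one_I=f_{I,1}>0$ on $I$. So large constants are supersolutions. At a negative minimum of a supersolution we have $f_{I,1}g\ge\varphi+F+f$, which bounds all supersolutions from below. Lowering $g$ at one site raises $Ag$ at all the others. Hence the closed set of supersolutions is stable under minima and has a least element. If the inequality were strict at some site, that element could be lowered there. It could also be lowered if i) failed. For ii), substitute $g=G_If+\eta$ and note that $\varphi(x,y+G_If(x))$ has the law of $\varphi$.
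\end{proof}

Very negative constants are subsolutions. The solution of~\eqref{model} in $I$ that starts from one of them increases and stays below every supersolution. Therefore $\eta_L=S_{I_L}(0)$. By ii), a change of $F$ shifts the law of $\eta_L$ by a deterministic function, so that $w$ does not depend on $F$. We abbreviate
\[
S_I[b]=S_I(f_{I,b}),\qquad X_I(f)=\max_I|S_I(f)-G_If|,\qquad X_L=\max|\eta_L|.
\]
If $I$ has radius $L$ and $f$ is deterministic, then $X_I(f)$ has the law of $X_L$ and depends only on the columns $\xi_x$, $x\in I$. We use this throughout.

\subsection{Estimates for the elastic operator}

Fix $\theta\in(0,1/6]$. Constants $c,C$ may depend on $\theta$ and $\rho$. For a window $I$ with center $x_I$ we set
\[
\|b\|_I=\sup_{x\in\Z}\frac{|b(x)|}{(1+|x-x_I|/|I|)^{1-\theta/4}},\qquad
[u]_I=\max_{\frac12I}|u|+\Big(\frac1{|I|}\sum_Iu^2\Big)^{1/2}.
\]
We measure the failure of $g$ to be harmonic by $e_I(g)=[g-h_{I,g}]_I$. Since $f_{I,1}\asymp1/d_I$ and $G_If_{I,1}=1$, we have
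\begin{equation}\label{load}
|f_{I,b}|\le C\|b\|_I\,f_{I,1},\qquad |h_{I,b}|+e_I(b)\le C\|b\|_I .
\end{equation}

The potential kernel $\pk(x)=\frac1\pi\sum_{j=1}^{|x|}(j-\frac12)^{-1}=\frac1\pi\log(1+|x|)+O(1)$ satisfies $A\pk=-\delta_0$, as one checks by Fourier transform. For $x,z\in I$,
\begin{gather}
\pk(d_I(z))\le G_I(x,z)+\pk(x-z)\le\pk(|I|)+C,\qquad c\,d_I\le G_I1\le C|I|,\label{green}\\
G_I(x,z)\le C\big(d_I(z)/(1+|x-z|)\big)^{1/2}.\label{greenb}
\end{gather}
Indeed, $G_I(\cdot,z)+\pk(\cdot-z)$ is the harmonic extension of $\pk(\cdot-z)$. The lower bound on $G_I1$ holds because a smooth bump $\chi$ of height one and width $d$ has $|A\chi|\le C/d$. For~\eqref{greenb}, let $I$ have left endpoint $1$ and put $c_j=4^{-j}\binom{2j}j$, with $c_j=0$ for $j<0$. The factorization of the symbol into $(1-e^{ik})^{1/2}(1-e^{-ik})^{1/2}$ shows that $u(x)=\sum_{j\ge1}c_{x-j}c_{z-j}\ge0$ solves $Au=\delta_z$ on $\{x\ge1\}$. Thus $G_I(x,z)\le u(x)\le c_{|x-z|}\sum_{j<z}c_j$. The right endpoint is treated in the same way.

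For $8\le\ell\le R/4$ we fix a \emph{covering} of $I_R$ by at most $CR/\ell$ windows of radius $\ell$ inside $I_R$. We choose it so that each $x\in I_R$ lies in a window $I(x)$ of one of two kinds. Either $x$ is within $\ell/4$ of the center of $I(x)$. Or $I(x)$ shares an endpoint with $I_R$ and $x$ lies in the half next to that endpoint, in which case we call $x$ an \emph{edge point}. Then
\begin{equation}\label{cover}
\big(G_{I(x)}A\one_{I_R}\big)(x)\ge c\,\ell/R\ \text{ for all }x,\qquad \big(G_{I(x)}A\one_{I_R}\big)(x)\ge\tfrac12\ \text{ for edge points}.
\end{equation}
For points of the first kind, use $A\one_{I_R}\ge c/R$ and~\eqref{green}. For a left edge point, split $f_{I(x),1}=f^{\rm l}+f^{\rm r}$ into the contributions of the two sides. The function $f^{\rm l}-f^{\rm r}$ is odd about the center and nonnegative on the left half. Since $J$ decreases with distance, the maximum principle for odd functions gives $G_{I(x)}f^{\rm l}\ge G_{I(x)}f^{\rm r}$ there. The two add up to $1$, and $A\one_{I_R}\ge f^{\rm l}$.

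The exterior data of a window will usually depend on the medium. The next lemma reduces them to finitely many deterministic loads.

\begin{lemma}[Brackets]\label{lem:brackets}
For every $\eps\in(0,1)$ and every window $I$ there is a set $\F_I$ of loads, with cardinality bounded in terms of $\eps$, such that the following holds. Each $f\in\F_I$ has $|G_If|\le C$. Whenever $\|b\|_I\le1$ and $\lambda$ is a constant with $|\lambda|\le1/|I|$, there are $f^\pm\in\F_I$ with
\[
f^-\le f_{I,b}+\lambda\le f^+,\qquad[G_I(f^+-f^-)]_I\le\eps .
\]
\end{lemma}

\begin{proof}
The function $f_{I,b}+\lambda$ is bounded by $Cf_{I,1}$, and its differences are bounded by $C/d_I^2$. Let $s$ be small. On $\{d_I\ge s|I|\}$ we can therefore enclose it between two functions that differ by at most $s/|I|$, are bounded by $Cf_{I,1}$, and belong to a family whose size depends only on $s$. On the layer $\{d_I<s|I|\}$ we put $f^\pm=\pm Cf_{I,1}$. By~\eqref{greenb} and $G_If_{I,1}=1$, the layer contributes at most $C\min\{1,(s|I|/d_I)^{1/2}\}$ to $G_I(f^+-f^-)$. The rest contributes at most $Cs$.
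\end{proof}

Finally, we recover a function from its errors $e_Q$ in windows $Q$ that shrink towards the origin. Let $\kappa>0$ be small, and let $\psi\ge0$ be smooth and supported in $(-1,1)$ with $\sum_n\psi(\cdot-n)=1$. The functions $\psi(\kappa^{-1}\log(\pm x)-n)$ on $\{\pm x\ge1\}$, $n\ge0$, together with $\delta_0$, form a partition of unity on $\Z$. To each nonzero member we attach a smallest window $Q$ such that $\frac12Q$ contains its support. We denote the member by $\psi_Q$ and put $\ell_Q=e^{\kappa n}$, with $\ell_{\{0\}}=1$. These are the \emph{Whitney windows}, counted with multiplicity. Each meets a bounded number of others and has $|Q|\le C(1+\kappa\ell_Q)$. All of them except $\{0\}$ lie strictly on one side of the origin. We also introduce the weights
\[
\omega_s(t)=\max\{t^s,t^{1-s}\},\qquad0<s<1/2 .
\]

\begin{lemma}[Representation]\label{lem:rep}
Let $g$ be constant outside a finite set, and put $k_x=\pk-\pk(\cdot-x)$. Then
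\[
g(x)-g(0)=\sum_Q\langle\psi_Qk_x,Ag\rangle,\qquad
|\langle\psi_Qk_x,Ag\rangle|\le C_\kappa\,e_Q(g)\log(1+|x|/\ell_Q).
\]
In particular, the windows with $e_Q(g)\le e\,\omega_s(\ell_Q/r)$ contribute at most $C_{\kappa,s}\,e\,\omega_s(|x|/r)$ to the sum.
\end{lemma}

\begin{proof}
The identity holds because $Ak_x=\delta_x-\delta_0$. If $u$ is supported in $Q$, then $\langle u,Ag\rangle=\langle Au,(g-h_{Q,g})\one_Q\rangle$, and so
\begin{equation}\label{test}
|\langle u,Ag\rangle|\le|Q|^{1/2}\|\nabla u\|_2\,e_Q(g).
\end{equation}
Suppose that $Q=\{0\}$ or $|x|/\ell_Q\notin(\frac12,2)$. Then $|k_x|+\ell_Q|\nabla k_x|\le C\log(1+|x|/\ell_Q)$ on $Q$, and~\eqref{test} gives the bound. Otherwise we write $A(\psi_Qk_x)=\psi_Q(x)\delta_x+[A,\psi_Q]k_x$. The symbol of $A$ is $1$-Lipschitz, so the commutator has norm at most $\int_{-\pi}^\pi|k||\hat\psi_Q(k)|\,\mathrm{d}k\le C_\kappa/\ell_Q$ on $\ell^2$. Since $\|k_x\|_2\le C|x|^{1/2}$, the bound follows again. The last claim is obtained by summing geometric series.
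\end{proof}

As a special case, if $|g|\le1$ and $Ag=0$ on $I_r$, then
\begin{equation}\label{lip}
|g(x)-g(0)|\le C|x|/r .
\end{equation}

\section{Fluctuations of pinned states}\label{sec:fluct}

\subsection{The threshold force of a finite sample}

We first show that the profile $b$ in~\eqref{width} can be removed by a choice of the force.

\begin{lemma}\label{lem:force}
For every large $L$ there is a number $F_L$ such that, for $F=F_L$,
\[
\P\big(X_\ell>Cw(L)\big)\le\ell/L\qquad\text{for }1\le\ell\le L/8 .
\]
Moreover, $|F_L-F_{L'}|\le C(w(L)+w(L'))/L$ for $L\le L'\le2L$.
\end{lemma}

\begin{proof}
Take $F=0$, $w=w(L)$, a profile $b$ as in~\eqref{width}, and $\ell_1=\lfloor L/8\rfloor$. If $|\eta_L-b|\le w$, then every window $I\subset I_L$ has $S_I[b-w]\le b+w$ and $S_I[b+w]\ge b-w$. Put $b_x=G_{I_{\ell_1}}\big((Ab)(x+\cdot)\big)$. Proposition~\ref{prop:pinned} ii) gives
\[
\P\big(\max|\eta_{\ell_1}-b_x|>2w\big)\le2\cdot10^{-3}\qquad\text{for }|x|\le\ell_1 .
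\]
In particular $|b_x-b_0|\le4w$. Let $\chi\ge0$ be a smooth bump on $I_{\ell_1}$ with sum one, so that $|A\chi|\le C/L^2$. The function
\[
\bar f(x)=\sum_z\chi(z)Ab(x+z)=\langle A\chi,b_x\rangle
\]
is within $Cw/L$ of $\bar f(0)$ on $I_{\ell_1}$, and $G_{I_{\ell_1}}\bar f=\sum_z\chi(z)b_z$. Hence $|b_0-\bar f(0)G_{I_{\ell_1}}1|\le Cw$. For the force $F_L=-\bar f(0)$ we thus have $\P(X_{\ell_1}>t)\le2\cdot10^{-3}$ with $t=Cw$.

Now $I_{\ell_1}$ contains $n\ge L/(48\ell)$ disjoint windows $I$ of radius $\ell$. If $X_{\ell_1}\le t$, all of them have $S_I[-t]\le t$. By independence, $\P(\max\eta_\ell\le2t)^n\ge0.998$. The same holds for $-\eta_\ell$, and the first claim follows. For the second, note that the laws of $\eta_{\ell_1}(0)$ at the forces $F_L$ and $F_{L'}$ differ by a shift of size at least $cL|F_L-F_{L'}|$.
\end{proof}

Let $L$ be large with $w(L)\le L$. Put $I=I_{L/8}$ and $F=F_L$, and define
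\[
g_\lambda=S_I(\lambda\one_{\frac12I}),\qquad\Theta=\sup\{\lambda:g_\lambda(0)\le0\}.
\]
So $\Theta$ is the largest additional force for which some supersolution has $g(0)\le0$. It is almost surely finite by Proposition~\ref{prop:pinned} ii), and the supremum is attained because limits of supersolutions are supersolutions. Apply Lemma~\ref{lem:force} to $g_{\pm\lambda_0}$, where $\lambda_0=Cw(L)/L$ with $C$ large. By monotonicity, the event
\[
E=\Big\{|\Theta|\le\lambda_0,\ \ \max|g_\Theta|\le C'w(L),\ \ \max_{x\in I}|\varphi(x,g_\Theta(x))|\le\log L\Big\}
\]
has probability at least $1/2$.

We identify $z=(x,k)\in\Z^2$ with the \emph{cell} $\{x\}\times[k,k+1)$. Let $Z$ be the set of cells with $x\in\frac12I$ and $|k|\le C'w(L)+3$. Given a total order on $\Z^2$, let $\mathcal G_{<z}$ be the $\sigma$-algebra of the noise in the cells that precede $z$.

\begin{proposition}[Variance estimate]\label{prop:variance}
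There is a probability measure $\hat\P$ on pairs $(z,\xi)$, $z\in Z$, with the following properties. Almost surely under $\hat\P$, the event $E$ occurs and $z=(x,k)$ satisfies $|g_\Theta(x)-k|\le2$. For every total order and all $\mathcal G_{<z}$-measurable $\Phi_z\ge0$,
\begin{equation}\label{palm}
\hat\E\,\Phi_z\le\sigma\Big(\frac1{|Z|}\sum_{z\in Z}\E\,\Phi_z^2\Big)^{1/2},\qquad\sigma=C\big(w(L)^3/L\big)^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\tilde\Theta$ be $\Theta$ truncated at $\pm2\lambda_0$. The integrals $\xi_z$ of the noise over the cells $z\in Z$ are standard Gaussians, independent of each other and of the remaining randomness. Adding $t>0$ to the noise on such a cell raises $\varphi$ by at most $\bar\rho t$. So $\tilde\Theta$ is a decreasing Lipschitz function of $(\xi_z)_{z\in Z}$, and it is almost surely differentiable. Put $W_z=-\partial\tilde\Theta/\partial\xi_z\ge0$.

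If $|g_\Theta(x)-k|>2$, raising $\xi_z$ leaves $g_\Theta$ a supersolution, and therefore $W_z=0$. On $E$, lowering all $\xi_z$ by $t$ makes $g_\Theta$ a supersolution for the additional force $\Theta+\bar\rho t$, and therefore $\sum_zW_z\ge\bar\rho$. We define $\hat\P$ by normalizing $W_z\one_E\,\P(\mathrm{d}\xi)$, which has total mass at least $\bar\rho/2$.

The increments $D_z=\E[\tilde\Theta\mid\mathcal G_{\le z}]-\E[\tilde\Theta\mid\mathcal G_{<z}]$ are orthogonal. Gaussian integration by parts gives $\E[W_z\mid\mathcal G_{<z}]=-\E[\xi_zD_z\mid\mathcal G_{<z}]$. Thus
\[
\sum_{z\in Z}\E\big(\E[W_z\mid\mathcal G_{<z}]^2\big)\le\operatorname{Var}\tilde\Theta\le4\lambda_0^2 .
\]
Since $|Z|\le CLw(L)$, the Cauchy--Schwarz inequality yields~\eqref{palm}.
\end{proof}

The choice $\Phi_z=1$ shows that $\sigma\ge1$. Consequently,
\begin{equation}\label{ccfs}
w(L)\ge cL^{1/3}\quad\text{for all }L.
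\end{equation}
The rest of the paper constructs better choices of $\Phi_z$.

\subsection{Regular scales}

We call an integer $r\ge1$ a \emph{regular scale} if
\[
w(L)\le w(r)\,\omega_\theta(L/r)\qquad\text{for all }L\ge1 .
\]
Assume that a regular scale exists. By Lemma~\ref{lem:force}, $F_L$ then converges to a number $F^*$, and every regular $r$ satisfies
\begin{equation}\label{fstar}
|F_L-F^*|\le Cw(r)\,\omega_\theta(L/r)/L .
\end{equation}
\emph{From now on $F=F^*$.} Until the end of Section~\ref{sec:skip}, $r$ is a sufficiently large regular scale and $w=w(r)$. No constant depends on $r$. Lemma~\ref{lem:force} and~\eqref{fstar} give, for large $L$,
\begin{equation}\label{weaktail}
\P\big(X_\ell>Cw\,\omega_\theta(L/r)\big)\le\ell/L\qquad\text{for }1\le\ell\le L/8 .
\end{equation}
This tail estimate improves itself.

\begin{proposition}[Tails]\label{prop:tails}
With $p=4/\theta$, for all $\ell\ge0$ and $t>0$,
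\[
\P\big(X_\ell>t\,w\,\omega_\theta((1+\ell)/r)\big)\le Ct^{-p}.
\]
\end{proposition}

\begin{proof}
Let $K$ be large, $R\ge8K$, $\ell=\lfloor R/K\rfloor$ and $\tau(t)=\P(X_\ell>t)$. We claim that
\begin{equation}\label{twodefects}
\P(a<X_R\le2a)\le CK^3\tau(ca/\log K)+CK^6\tau(ca/K)^2\qquad\text{for all }a>0.
\end{equation}
Cover $I_R$ by windows of radius $\ell$, and consider the barriers
\[
b=s\one_{I_R}+\frac{c_0a}{\ell\log K}\,G_{I_R}\one_B .
\]
Here $B$ is the union of all windows that meet a given one, and $s$ runs from $2a$ down to $a/2$ in steps of size $\Delta\asymp a/K$. There are at most $CK^2$ barriers. By~\eqref{green}, the second term is at most $a/2$ if $c_0$ is small. By~\eqref{green} and~\eqref{cover}, we can choose $\Delta$ and some $\Delta'\asymp a/\log K$, $\Delta'\ge\Delta$, so that $(b-h_{I(x),b})(x)$ is at least $2\Delta$ for all $x$, and at least $2\Delta'$ if $I(x)\subset B$.

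Call a window $I$ defective if $X_I(\pm f_{I,b})>\Delta$ for some barrier and some sign. Outside an event whose probability is bounded by the right side of~\eqref{twodefects}, no two disjoint windows are defective and all $X_I(\pm f_{I,b})$ are at most $\Delta'$. In that case choose $B$ to contain all defective windows. If $\eta_R\le b$, then for each $x\in I_R$
\[
\eta_R(x)\le S_{I(x)}[b](x)\le b(x)-\Delta .
\]
So $\eta_R\le2a$ implies, step by step, $\eta_R\le a$. The same argument applies from below, and~\eqref{twodefects} follows.

Put $m(R)=\sup_tt\,\P(X_R>t)^{1/p}$. If $t\ge C_Kw\,\omega_\theta(R/r)$, then $\tau(ct/K)\le K^{-p-6}$ by~\eqref{weaktail}. Summing~\eqref{twodefects} over $a=2^jt$, $j\ge0$, we obtain for such $t$
\[
t^p\,\P(X_R>t)\le CK^3(\log K)^p\,m(\ell)^p\le K^4m(\ell)^p,
\]
provided that the constant $K$ is large enough. Hence
\[
m(R)\le\max\big\{K^\theta m(\ell),\,C_Kw\,\omega_\theta(R/r)\big\}.
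\]
Since $K^\theta\omega_\theta(\ell/r)\le\omega_\theta(R/r)$, the result follows by induction. For $R<8K$ we use that $m(R)\le C\le C'wr^{-\theta}$, by~\eqref{ccfs}.
\end{proof}

\subsection{Regions that throw the interface forward}

By the definition of $w$, the state $\eta_r$ deviates from zero by $w/2$ somewhere, with positive probability. We need more: a deviation that extends over a fixed fraction of the window and points upwards.

\begin{lemma}[Absence of spikes]\label{lem:spikes}
For each $s\in(0,1)$ there is $c_s>0$ with the following property. Let $sr\le r'\le r$, and suppose that $\P(\max(\pm\eta_{r'})\ge sw)\ge s$ for one of the signs. Then there is an interval $B\subset I_{r'}$ with $|B|\ge c_sr$ and $\P(\pm\eta_{r'}\ge sw/2\text{ on }B)\ge c_s$ for the same sign.
\end{lemma}

\begin{proof}
Both signs are treated alike, and we take $+$. Choose $\Lambda\ge1$ with $\P(X_{r'}>\Lambda w)\le s/4$. Cover $I_{r'}$ by windows $I$ of radius $\ell=\lfloor r'/K\rfloor$. In each of them, consider the loads in $\Lambda w\F_I$, with $\eps=s/(100\Lambda)$. Consider also the loads of the exterior data $t\one_{I_{r'}}$, where $t\le2\Lambda w$ is a positive multiple of $sw/10$. By Proposition~\ref{prop:tails}, all these loads satisfy $X_I(f)\le sw/100$, except with probability $C_sK\cdot K^{-4}$. Choose $K$ so that this is at most $s/4$.

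With probability at least $s/2$, all these bounds hold, $X_{r'}\le\Lambda w$, and $\eta=\eta_{r'}$ has a maximum $\eta(x)\ge sw$. Round $\eta(x)$ up to the next value $t$. If $x$ were an edge point,~\eqref{cover} would give $\eta(x)\le t/2+sw/100$, which is false. So $x$ is within $\ell/4$ of the center of $I=I(x)$. The brackets give $|\eta-h_{I,\eta}|\le sw/50$ on $\frac12I$. By~\eqref{lip}, $\eta\ge sw/2$ within distance $cs\ell/\Lambda$ of $x$. This neighborhood contains one of a bounded number of fixed intervals of length at least $c_sr$.
\end{proof}

\begin{proposition}[Forward excursions]\label{prop:forward}
There are $c_1>0$, a radius $r'\le r$ and an interval $B\subset I_{r'}$ with $|B|\ge c_1r$ such that $\P(\eta_{r'}\ge c_1w\text{ on }B)\ge c_1$.
\end{proposition}

\begin{proof}
We have $\P(X_r>w/2)>10^{-3}$. By Lemma~\ref{lem:spikes}, either the claim holds, or
\[
\P(\eta_r\le-c_2w\text{ on }B)\ge c_2
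\]
for an interval $B\subset I_r$ with $|B|\ge c_2r$. Assume the latter and put $\ell=\lfloor|B|/10\rfloor$. By Lemma~\ref{lem:spikes} again, it suffices to show that $\P(\max\eta_\ell\ge sw)\ge s$ for some constant $s>0$. Suppose that this fails for a very small $s$. We will construct a supersolution that lies much too low.

Let $K$ be a large integer, $R=Kr$, $n=\lceil K^{1-\theta/2}\rceil$ and $m=\lceil K^{\theta/8}\rceil$. Place $n$ evenly spaced groups in $I_{R/4}$, each made of $m$ adjacent disjoint translates of $I_r$. A \emph{selection} picks one translate from each group. Let $\mu_i$ be the uniform probability on the middle third of the copy of $B$ selected in group $i$. For a small constant $c_3$, define
\[
b=w\one_{I_R}+c_3w\sum_{i=1}^n\big(\pk*\mu_i-\pk(\lfloor R/2\rfloor)\big).
\]
Then $b\ge0$ outside $I_R$, $b(0)\le w-cnw$, and $Ab=wA\one_{I_R}-c_3w\sum_i\mu_i$.

For a translate $I$, let $b^I$ be the maximum of $b$ over all selections that contain $I$. A change of the selection in one group changes $b$ by at most $Cw\min\{\log K,mr/d\}$ at distance $d$ from that group. So for every selection containing $I$, the difference $b^I-b$ is at most $Cw(mn/K)\log K$ within distance $R/(8n)$ of $I$, and at most $Cw\log K$ everywhere. Hence $\|b^I-b\|_I/w\to0$ as $K\to\infty$. For $c_3$ small and $K$ large, \eqref{load} and~\eqref{green} then give
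\[
h_{I,b^I}\le b+c_3w\,G_I\mu_i+C\|b^I-b\|_I\le b+c_2w\quad\text{on }I .
\]
The events that $S_I[b^I]\le h_{I,b^I}-c_2w$ on the copy of $B$ in $I$ are independent, and each has probability at least $c_2$. With probability at least $1-n(1-c_2)^m\ge3/4$, one of them occurs in each group. For the corresponding selection, $S_I[b]\le b$ on all selected copies of $B$.

Next cover $I_R$ by windows of radius $\ell$. If $x$ lies in no selected copy of $B$, then $I(x)$ misses the supports of the $\mu_i$. By~\eqref{cover}, $(b-h_{I(x),b})(x)\ge cw/K$. If $s$ is small enough in terms of $K$, a union bound over all windows and all $m^n$ selections shows that, with probability at least $3/4$, we have $S_{I(x)}[b](x)\le b(x)$ for all such $x$.

Extend each of these local states by $b$ and take their minimum. At each $x\in I_R$ it is attained by a state whose window contains $x$. So the minimum is a supersolution on $I_R$, it has nonnegative exterior data, and it lies below $b$. Thus $\eta_R(0)\le w-cnw$ with probability at least $1/2$. For large $K$ this contradicts Proposition~\ref{prop:tails}, by which $X_R$ is at most of order $K^{1-\theta}w$.
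\end{proof}

Many forward excursions, joined by Harris' inequality, act like a strong force.

\begin{proposition}[Fast regions]\label{prop:fast}
There is $c_0>0$ such that for every $K_1$ there is $p_1>0$ with the following property. Let $D$ be a window with $r/c_0\le|D|\le K_1r$, let $w/c_0\le H\le c_0w|D|/r$, and let $0\le H_0\le H$. Then there is an increasing event $T$ with $\P(T)\ge p_1$ that depends only on $\varphi$ in $D\times[-H_0,3H]$. On $T$, every supersolution $g\ge-H_0$ on $D$ with exterior data $-H_0$ satisfies $g\ge H$ on $\frac12D$.
\end{proposition}

\begin{proof}
Let $\chi$ be a smooth cutoff that equals one on $\frac12D$ and is supported in the central three quarters of $D$. Put $b_t=-H_0+t\chi$, where $t\le2H$ runs through the nonnegative multiples of $c_1w/2$. Cover the support of $\chi$ by at most $CK_1$ translates $B'$ of the interval $B$ from Proposition~\ref{prop:forward}. For small $c_0$, the corresponding translates $I$ of $I_{r'}$ lie in $D$. Since $|Ab_t|\le Cc_0w/r$, they also satisfy $|b_t-h_{I,b_t}|\le c_1w/2$.

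Let $T_{I,t}$ be the following event: every $g\colon I\to[-H_0,\infty)$ that satisfies the supersolution inequality with exterior data $b_t$ at all sites where $g\le3H$ has $g\ge b_t+c_1w/2$ on $B'$. This event is increasing and depends only on $\varphi$ in $I\times[-H_0,3H]$.

With probability at least $c_1/2$, we have $S_I[b_t]\ge h_{I,b_t}+c_1w$ on $B'$ and $S_I[b_t]\le3H$ on $I$. In that case, for any $g$ as above, $\min\{g,S_I[b_t]\}$ is a supersolution, so that $g\ge S_I[b_t]$. Hence $\P(T_{I,t})\ge c_1/2$.

Let $T$ be the intersection of these at most $CK_1^2$ events. Harris' inequality bounds $\P(T)$ from below. On $T$, a supersolution as in the statement that lies above $b_t$ also lies above $b_t+c_1w\chi/2$. It lies above $b_0$, and thus above $-H_0+2H\chi$.
\end{proof}

\section{Points at which the interface cannot stop}\label{sec:skip}

To use~\eqref{palm}, we have to rule out a point without looking at the medium next to it. Let $\U\subset\Z\times\R$ and $\lambda\ge0$. We say that a function $g$, constant outside a finite set, is \emph{$\lambda$-pinned in $\U$} if the following two conditions hold.
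\begin{itemize}
\item[(P1)] $Ag(x)\ge\varphi(x,g(x))+F^*-\lambda$ whenever $(x,g(x))\in\U$.
\item[(P2)] On each window $I$, the function $g$ lies below every supersolution with load $f_{I,g}+\lambda$ whose graph is contained in $\U$.
\end{itemize}
This property involves $\varphi$ only in $\U$. By Proposition~\ref{prop:pinned} i), a state $S_I(f)$ with $|f|\le\lambda$ is $\lambda$-pinned in every subset of $I\times\R$.

Pinned functions are almost harmonic. Given $\eps$ and a window $I$, let $Y_I$ be the largest number $2^n$, $n\ge0$, for which some $f\in\F_I$ has $X_I(2^nf)>\eps2^n$. Put $Y_I=1$ if there is none. By Proposition~\ref{prop:tails} and~\eqref{ccfs}, each Whitney window satisfies
\begin{equation}\label{Y}
\E\,Y_Q\le1+C_\eps\E\,X_Q(0)\le C_\eps\,w\,\omega_\theta(\ell_Q/r).
\end{equation}

\begin{lemma}\label{lem:harm}
Let $g$ be $\lambda$-pinned in $\U$, and let $a=\max\{\|g\|_I,Y_I,\lambda|I|\}$. If $\U$ contains $I\times[-Ca,Ca]$, then
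\[
e_I(g)\le C\big(\eps\|g\|_I+Y_I+\lambda|I|\big).
\]
The constants do not depend on $\eps$.
\end{lemma}

\begin{proof}
Take $2^n\in(a,2a]$. Lemma~\ref{lem:brackets} provides a lower bracket $f^-$ for $2^{-n}(f_{I,g}-\lambda)$ and an upper bracket $f^+$ for $2^{-n}(f_{I,g}+\lambda)$. Since $2^n>Y_I$, the states $S_I(2^nf^\pm)$ are within $\eps2^n$ of $2^nG_If^\pm$. Their graphs, and that of $g$ over $I$, lie in $\U$. By (P1) and (P2), $g$ lies between them. Hence $e_I(g)\le C(\eps a+\lambda|I|)$.
\end{proof}

Given $\Lambda$ and $K$, consider the annulus
\[
\U_r=\{|x|\le Kr,\ |y|\le Kw\}\setminus\{|x|\le r/K,\ |y|\le w\}.
\]
We say that \emph{the origin is skipped at scale $r$} if there is no function $g$ that is $\frac w{Kr}$-pinned in $\U_r$ and satisfies
\begin{equation}\label{class}
|g(x)|\le\Lambda\,w\,\omega_{\theta/2}\big((1+|x|)/r\big)\qquad\text{for all }x .
\end{equation}
This event depends only on $\varphi$ in $\U_r$.

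\begin{theorem}[Skipped points]\label{thm:skip}
There is $p_0>0$ such that for every $\Lambda$ there is $K$ with the following property. At every sufficiently large regular scale, the origin is skipped with probability at least $p_0$.
\end{theorem}

It is essential that $p_0$ does not depend on $\Lambda$. In the proof we put a narrow fast region beside the origin. From a distance it acts as a point force $m$, and each possible value of $m$ is incompatible with an interface that rests at the origin.

\begin{proof}
We choose $M$ large, $\kappa$ small, $\eps$ small and an integer $K_1$ large, in this order and independently of $\Lambda$. The constants $c,C$ do not depend on these choices. Put
\begin{gather*}
R=K_1r,\qquad H=K_1^{1-\theta/2}w,\qquad H_0=\kappa^{1/4}H,\qquad\omega=\omega_{\theta/4},\\
D=R+I_{\kappa R},\qquad I^*=R+I_{R/2},\qquad x_1=R+\lceil\sqrt\kappa R\rceil .
\end{gather*}

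\emph{Step 1: the medium.} Let $T$ be the event of Proposition~\ref{prop:fast}, and consider five further events.
\begin{itemize}
\item[(T1)] $Y_Q\le\eps H\omega(\ell_Q/R)$ for all Whitney windows $Q$ that do not meet $D$.
\item[(T2)] $S_{I^*}[-s]\ge-2s$ for all $s=2^jH_0/4$, $j\ge0$.
\item[(T3)] For all $s=2^jH$, $j\ge3$, some supersolution on $I^*$ with exterior data $s$ has its values in $[s/2,2s]$.
\item[(T4)] Some supersolution on $I_{MR}$ with exterior data $-4H_0$ has its values in $[-5H_0,-3H_0]$.
\item[(T5)] Every supersolution $g$ on $I^*$ with exterior data $-H_0$ and with $g\ge H$ on $\frac12D$ has $g(x_1)\ge t-2H_0$, where $t=cH/\log(1/\kappa)$.
\end{itemize}
The probability of each tends to one as $K_1\to\infty$. For (T1)--(T4) this follows from~\eqref{Y} and Proposition~\ref{prop:tails}, because $w\,\omega_\theta(\ell/r)\le K_1^{-\theta/2}H\omega_\theta(\ell/R)$. For (T5), let $\mu$ be the uniform probability on $\frac12D$ and put $f=t\mu-H_0f_{I^*,1}$. By~\eqref{green}, $tG_{I^*}\mu\le H$ and $G_{I^*}\mu(x_1)\ge1$. If $X_{I^*}(f)\le H_0$, then $S_{I^*}(f)\le H$, and so $\min\{g,S_{I^*}(f)\}$ is a supersolution with load $f$. Thus $g(x_1)\ge S_{I^*}(f)(x_1)\ge t-2H_0$.

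Each of (T1), (T3), (T4) is independent of $T$. The events (T2) and (T5) are increasing. So for large $K_1$, each of the five has conditional probability at least $9/10$ given $T$, and all six events hold with probability at least $p_0=p_1/2$. Assume that they do. Suppose that $g$ is $\lambda$-pinned in $\U_r$, with $\lambda=w/(Kr)$, and satisfies~\eqref{class}.

\emph{Step 2: the shape of $g$.} Let
\[
a=H+\sup_x\frac{|g(x)|}{\omega((1+|x|)/R)} .
\]
By~\eqref{class}, $a/w$ is bounded in terms of $\Lambda$ and $K_1$. We claim that
\begin{equation}\label{errors}
e_Q(g)\le C\eps a\,\omega(\ell_Q/R)\qquad\text{if }Q\cap D=\emptyset .
\end{equation}
The ratio $\omega_{\theta/2}(u)/\omega(u)$ tends to zero as $u\to0$ and as $u\to\infty$. Hence there is $K_2$, depending on $\Lambda$, such that~\eqref{errors} follows from~\eqref{load} and~\eqref{class} whenever $\ell_Q/r\notin[1/K_2,K_2]$. For the same reason $|g(0)|\le\eps H\omega(1/R)$ when $r$ is large. For the remaining windows, \eqref{errors} follows from Lemma~\ref{lem:harm} and (T1) if $K$ is large. We take $K$ so large that all comparisons below also take place in $\U_r$, and that $\lambda\le wf_{I,1}$ for $I=I^*$ and $I=I_{MR}$.

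A bounded number of Whitney windows meet $D$. They lie within $C\kappa R$ of $R$ and have $e_Q(g)\le Ca$. Let $m$ be the sum of $\langle\psi_Q,Ag\rangle$ over them. If $|x-R|\ge\sqrt\kappa R$, then $|\nabla k_x|\le C\min\{1,|x|/R\}/(\sqrt\kappa R)$ on these windows. By~\eqref{test}, replacing $k_x$ by $k_x(R)$ in their terms costs at most $C\sqrt\kappa\,a\min\{1,|x|/R\}$. With $\eps$ small in terms of $\kappa$, Lemma~\ref{lem:rep} and~\eqref{errors} now give
\begin{equation}\label{shape}
\big|g(x)-m\big(\pk(R)-\pk(R-x)\big)\big|\le C\sqrt\kappa\,a\,\omega\big((1+|x|)/R\big)\quad\text{for }|x-R|\ge\sqrt\kappa R .
\end{equation}

It follows that $|f_{I^*,g}|+\lambda\le a'f_{I^*,1}$, where $a'=C(|m|+\sqrt\kappa\,a)$. From (P1), (T2), (P2) and (T3) we obtain
\begin{equation}\label{inside}
-\max\{4a',H_0/2\}\le g\le\max\{4a',16H\}\quad\text{on }I^* .
\end{equation}
Together with~\eqref{shape} this gives $a\le C(|m|+\sqrt\kappa\,a+H)$. For small $\kappa$ we conclude that
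\[
\sqrt\kappa\,a\le C\kappa^{1/4}(|m|+H_0),\qquad a'\le C_1|m|+H_0/8 .
\]

\emph{Step 3: the value of $m$.} Put $m_0=H_0/(8C_1)$.

Suppose that $m\ge m_0$. Then $g$ is very low far from the origin. Indeed, \eqref{shape} and~\eqref{load} give
\[
f_{I_{MR},g}+\lambda\le m\Big(-\frac1\pi\log M+C+C\kappa^{1/4}M\Big)f_{I_{MR},1}\le-4H_0f_{I_{MR},1}
\]
for $M$ large and $\kappa$ small. The graph of the supersolution in (T4) lies in $\U_r$, since $3H_0>w$. By (P2), $g(0)\le-3H_0$. This contradicts $|g(0)|\le\eps H\omega(1/R)$.

Suppose that $m\le-m_0$. Then~\eqref{inside} gives $g(x_1)\ge-8C_1|m|$, while~\eqref{shape} gives $g(x_1)\le-|m|\big(\frac1{2\pi}\log\frac1\kappa-C\big)$. This is impossible for small $\kappa$.

Suppose finally that $|m|<m_0$, so that $a'\le H_0/4$. Then $g\ge-H_0$ on $I^*$, and its restriction to $I^*$ is a supersolution with exterior data $-H_0$. The same is then true of its restriction to $D$. On $T$ we get $g\ge H$ on $\frac12D$, and (T5) yields $g(x_1)\ge cH/\log(1/\kappa)-2H_0$. But~\eqref{shape} gives $g(x_1)\le CH_0\log(1/\kappa)$. Since $H_0=\kappa^{1/4}H$, this is again impossible for small $\kappa$.
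\end{proof}

\section{Power laws at the depinning transition}\label{sec:power}

\subsection{The gain from each regular scale}

Let $N_\theta(L)$ be the number of intervals $[2^i,2^{i+1})$ that contain a regular scale between $L^{1/10}$ and $L$.

\begin{theorem}[Lower bound on the width]\label{thm:gain}
There is $c>0$ such that, for all $L$,
\[
w(L)\ge c\,L^{1/3}\exp\big(cN_\theta(L)\big).
\]
\end{theorem}

\begin{proof}
By~\eqref{ccfs} we may assume that $L$ and $N_\theta(L)$ are large, and clearly also that $w(L)\le L$. Let $\Lambda_0$ be a large constant, to be fixed at the end. Put $\Lambda=C_2\Lambda_0$, with $C_2$ from Step 1, and take $K$ from Theorem~\ref{thm:skip}. Choose regular scales
\[
L^{1/10}\le r_1<\dots<r_n\le L/K',\qquad r_{j+1}\ge K'r_j,\qquad n\ge c_{K'}N_\theta(L),
\]
where $K'$ is large in terms of $K$. Write $w_j=w(r_j)$. Regularity gives $w_{j+1}\ge(K')^\theta w_j$.

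For a cell $z$, consider the following events in the medium translated so that $z$ is the origin. Let $\mathcal S_j(z)$ be the event that the origin is skipped at scale $r_j$. Let $\mathcal B_j^-(z)$ be the event that
\begin{equation}\label{bad}
Y_Q>\Lambda_0\,w_j\,\omega_{\theta/2}(\ell_Q/r_j)
\end{equation}
for some Whitney window to the left of the origin. Define $\mathcal B_j^+(z)$ in the same way on the right. Here $\kappa$ is fixed and $\eps$ is a small constant.

\emph{Step 1: under $\hat\P$, the event $\mathcal S_j(z)$ implies $\mathcal B_j^-(z)\cup\mathcal B_j^+(z)$.} Let $z=(x_0,k)$ and $g=g_\Theta(x_0+\cdot)-k$. In the translated medium, $g$ is $\lambda$-pinned in $I_{L/20}\times\R$ with $\lambda=|F_L-F^*|+\lambda_0$. By~\eqref{fstar},
\[
\lambda\le C\,\frac{w_j}{r_j}\Big(\frac{r_j}L\Big)^\theta\le\frac{w_j}{Kr_j}.
\]
Suppose that neither of $\mathcal B_j^\pm(z)$ occurs, and put $a=\sup_x|g(x)|/\omega_{\theta/2}((1+|x|)/r_j)$. We claim that every Whitney window satisfies
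\[
e_Q(g)\le C(\eps a+\Lambda_0w_j)\,\omega_{\theta/2}(\ell_Q/r_j).
\]
For $Q\ne\{0\}$ with $\ell_Q\le L/40$, this is Lemma~\ref{lem:harm}. For larger $\ell_Q$, it holds because $|g|\le Cw(L)\le Cw_j\omega_\theta(L/r_j)$. For $Q=\{0\}$, the equation and the event $E$ give $|Ag(0)|\le C\log L$. This is less than $w_jr_j^{-\theta/2}$, by~\eqref{ccfs} and $r_j\ge L^{1/10}$.

Since $|g(0)|\le2$, Lemma~\ref{lem:rep} gives $a\le C(\eps a+\Lambda_0w_j)$. For small $\eps$ we get $a\le C_2\Lambda_0w_j$. Thus $g$ satisfies~\eqref{class}, and $\mathcal S_j(z)$ does not occur.

\emph{Step 2: the events $\mathcal B_j^\pm$ are rare under $\hat\P$.} Put $t_{Qj}=|\log(\ell_Q/r_j)|$. By~\eqref{Y}, the $\P$-probability of~\eqref{bad} is at most $C\Lambda_0^{-1}e^{-\theta t_{Qj}/2}$. Let $\nu_Q$ be the number of $j$ for which~\eqref{bad} holds. If $j$ has the largest $t_{Qj}$ among them, then $\nu_Q\le2t_{Qj}+1$. Therefore
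\[
\E\,e^{\theta\nu_Q/8}\le1+C\Lambda_0^{-1}\sum_je^{-\theta t_{Qj}/4}.
\]
The Whitney windows split into a bounded number of families of disjoint windows, and within each family the $\nu_Q$ are independent. By H\"older's inequality there is $c_4>0$ such that $\Phi_z=\exp\big(c_4\sum_j\one_{\mathcal B_j^-(z)}\big)$ satisfies $\E\,\Phi_z^2\le e^{Cn/\Lambda_0}$.

If the cells are ordered column by column from left to right, $\Phi_z$ is $\mathcal G_{<z}$-measurable. We apply~\eqref{palm} and Jensen's inequality, and then do the same from right to left. The result is
\begin{equation}\label{rare}
\sum_{j=1}^n\Big(\hat\P\big(\mathcal B_j^-(z)\big)+\hat\P\big(\mathcal B_j^+(z)\big)\Big)\le C\log\sigma+Cn/\Lambda_0,
\end{equation}
where $C$ does not depend on $\Lambda_0$, $K$ or $K'$.

\emph{Step 3: the events $\mathcal S_j$ are not rare under $\hat\P$.} We need an order in which an annulus often comes before its center. Let $N\ge100K^2$ be a power of $3$. Choose powers of $3$ with $a_j\in(\frac{r_j}{6K},\frac{r_j}{2K}]$ and $b_j\in(\frac{w_j}6,\frac{w_j}2]$. Tile $\Z^2$ by \emph{small boxes} of size $a_j\times b_j$ and by \emph{large boxes} of size $Na_j\times Nb_j$. For large $K'$ we have $Na_j\le a_{j+1}$ and $Nb_j\le b_{j+1}$, so these $2n$ tilings can be nested. Order the cells so that each box is an interval of the order, and so that within each large box the central small box comes last. Finally, translate this order by a uniformly chosen element of a largest box, independently of everything else.

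Let $\iota_j(z)$ be the indicator that $z$ lies in a central small box of level $j$. For each fixed $z$, these indicators are independent with mean $N^{-2}$. If $\iota_j(z)=1$, all cells on which $\mathcal S_j(z)$ depends lie in the large box of $z$ but outside its small box, so they precede $z$. Hence, for each translation,
\[
\Phi_z=\exp\Big(-\sum_j\iota_j(z)\one_{\mathcal S_j(z)}\Big)
\]
is $\mathcal G_{<z}$-measurable. The events $\mathcal S_1(z),\dots,\mathcal S_n(z)$ depend on disjoint sets of cells, and each has $\P$-probability at least $p_0$. Averaging also over the translation, we find
\[
\E\,\Phi_z^2\le\big(1-\tfrac12p_0N^{-2}\big)^n,\qquad\hat\E\log\Phi_z=-N^{-2}\sum_j\hat\P\big(\mathcal S_j(z)\big).
\]
By~\eqref{palm} and Jensen's inequality,
\begin{equation}\label{frequent}
\sum_{j=1}^n\hat\P\big(\mathcal S_j(z)\big)\ge\tfrac14p_0n-N^2\log\sigma .
\end{equation}

By Step 1, the left side of~\eqref{frequent} is at most the left side of~\eqref{rare}. Since $p_0$ does not depend on $\Lambda$, we can fix $\Lambda_0$ so that $C/\Lambda_0\le p_0/8$ in~\eqref{rare}. Then $(C+N^2)\log\sigma\ge p_0n/8$. As $\sigma^2=Cw(L)^3/L$, the theorem follows.
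\end{proof}

\subsection{The roughness exponent}

It remains to count regular scales.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
i) The first bound is~\eqref{ccfs}. Take $\theta=1/6$. Suppose that, for some small $s>0$, we have $w(\ell)\le\ell^{1/3}e^{s\sqrt{\log\ell}}$ for all large $\ell$. Let $L$ be large. Given an integer $r_0\in[L^{1/4},L^{1/2}]$, let $r$ maximize
\[
\ell\mapsto\log\big(w(\ell)\ell^{-1/3}\big)-\tfrac16|\log(\ell/r_0)| .
\]
By the triangle inequality, $w(\ell)\le w(r)\max\{(\ell/r)^{1/6},(\ell/r)^{1/2}\}$ for all $\ell$, so $r$ is regular. Comparison with $\ell=r_0$ and~\eqref{ccfs} give $|\log(r/r_0)|\le7s\sqrt{\log L}$. Hence $N_\theta(L)\ge cs^{-1}\sqrt{\log L}$, with $c$ independent of $s$. For small $s$, Theorem~\ref{thm:gain} then contradicts the assumed bound on $w(L)$.

ii) Take $\theta<\min\{1/6,1-\gamma\}$. Call $r_0$ a record if $w(\ell)\ell^{-\theta}\le w(r_0)r_0^{-\theta}$ for all $\ell\le r_0$. By~\eqref{flat}, the running maximum of $w(\ell)\ell^{-\theta}$ grows by a bounded factor across each dyadic interval, and it is at most $CL^{1/10}$ at $\ell=L^{1/10}$. By~\eqref{ccfs}, it is at least $cL^{1/6}$ at $\ell=L$. So for large $L$, at least $c\log L$ dyadic intervals between $L^{1/10}$ and $L$ contain a record.

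Given a record $r_0$, let $r$ maximize $w(\ell)\ell^{\theta-1}$ over $\ell\ge r_0$. By~\eqref{flat}, $r$ exists and $r\le Cr_0$. For $\ell\ge r_0$ we have $w(\ell)\le w(r)(\ell/r)^{1-\theta}$. For $\ell\le r_0$ we have $w(\ell)\le w(r_0)(\ell/r_0)^\theta\le w(r)(\ell/r)^\theta$. So $r$ is regular. Thus $N_\theta(L)\ge c\log L$ for large $L$, and Theorem~\ref{thm:gain} gives the claim.

iii) There is nothing to prove if $\zeta\ge1$. If $\zeta<1$, then~\eqref{flat} holds for every $\gamma\in(\zeta,1)$; in the slowly varying case this is Potter's bound. Now apply ii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BKS} I.~Benjamini, G.~Kalai and O.~Schramm. Noise sensitivity of Boolean functions and applications to percolation. \emph{Publ. Math. IH\'ES} 90 (1999).

\bibitem{BT} T.~Bodineau and A.~Teixeira. Interface motion in random media. \emph{Comm. Math. Phys.} 334 (2015).

\bibitem{CCFS} J.~T. Chayes, L.~Chayes, D.~S. Fisher and T.~Spencer. Finite-size scaling and correlation lengths for disordered systems. \emph{Phys. Rev. Lett.} 57 (1986).

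\bibitem{DEP} B.~Dembin, D.~Elboim and R.~Peled. Minimal surfaces in strongly correlated random environments. arXiv:2504.10379.

\bibitem{DDS} N.~Dirr, P.~W. Dondl and M.~Scheutzow. Pinning of interfaces in random media. \emph{Interfaces Free Bound.} 13 (2011).

\bibitem{DY} N.~Dirr and N.~K. Yip. Pinning and de-pinning phenomena in front propagation in heterogeneous media. \emph{Interfaces Free Bound.} 8 (2006).

\bibitem{DB} P.~W. Dondl and K.~Bhattacharya. Effective behavior of an interface propagating through a periodic elastic medium. arXiv:1206.2578.

\bibitem{DST} P.~W. Dondl, M.~Scheutzow and S.~Throm. Pinning of interfaces in a random elastic medium and logarithmic lattice embeddings in percolation. arXiv:1201.4836.

\bibitem{EK} D.~Erta\c{s} and M.~Kardar. Critical dynamics of contact line depinning. \emph{Phys. Rev. E} 49 (1994).

\bibitem{FI} J.~Fischer and J.~Ingmanns. A sufficient criterion for ballistic behavior of forced geometric motions in random environment. arXiv:2611.32724.

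\bibitem{LWC} P.~Le~Doussal, K.~J. Wiese and P.~Chauve. Two-loop functional renormalization group theory of the depinning transition. \emph{Phys. Rev. B} 66 (2002).

\bibitem{Mi} A.~A. Middleton. Asymptotic uniqueness of the sliding state for charge-density waves. \emph{Phys. Rev. Lett.} 68 (1992).

\bibitem{NF} O.~Narayan and D.~S. Fisher. Threshold critical dynamics of driven interfaces in random media. \emph{Phys. Rev. B} 48 (1993).

\bibitem{NP} C.~M. Newman and M.~S.~T. Piza. Divergence of shape fluctuations in two dimensions. \emph{Ann. Probab.} 23 (1995).

\bibitem{RK} A.~Rosso and W.~Krauth. Roughness at the depinning threshold for a long-range elastic string. \emph{Phys. Rev. E} 65 (2002).

\end{thebibliography}

\end{document}
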